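# Hyperbolic curves over $\overline{\mathbb F}_p$ are determined by their geometric fundamental groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every isomorphism between the tame, or the étale, fundamental groups of two hyperbolic curves over $\overline{\mathbb F}_p$ comes from a unique isomorphism of schemes. The curves may be affine or proper, and no Galois action is assumed. This proves Tamagawa's conjecture over $\overline{\mathbb F}_p$, in a strong form.

## 1. Introduction

Let $k=\overline{\mathbb F}_p$. A smooth connected curve of genus $g$ with $n$ punctures is *hyperbolic* if $2g-2+n>0$. In characteristic $0$ its geometric fundamental group depends only on $(g,n)$. Tamagawa conjectured that in characteristic $p$ this group determines the curve as a scheme [T2]. This "weak Isom-version conjecture" motivates the study of generalized Hasse–Witt invariants in [T3] and [Y1]. To my knowledge, the best previous results are the following.

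- The group determines $(g,n)$. This is due to Tamagawa [T1, T3], and to Yang [Y1] for pointed stable curves.
- Over $k$ the conjecture holds in genus $0$ (Tamagawa [T1, T3]) and in type $(1,1)$ (Sarashina [Sa], for odd $p$). For Yang's extensions of these cases, see [Y1, §1.5] and [Y2].
- Only finitely many hyperbolic curves over $k$ have a given tame fundamental group. This is due to Tamagawa [T4], after Raynaud [R2] and Pop–Saïdi [PS]. See also [To].

We prove the conjecture over $k$ for every $(g,n)$ and every $p$, and we determine all the isomorphisms.

**Theorem A.** *Let $U_1,U_2$ be hyperbolic curves over $k$. Let $\pi(\cdot)$ denote either the tame or the étale fundamental group. Then the natural map*
$$\operatorname{Isom}_{\rm schemes}(U_1,U_2)\longrightarrow \operatorname{Isom}(\pi(U_1),\pi(U_2))/\operatorname{Inn}\pi(U_2)$$
*is bijective.*

In particular, $\operatorname{Out}\pi(U)$ is an extension of an open subgroup of $\operatorname{Gal}(k/\mathbb F_p)$ by the finite group $\operatorname{Aut}_k(U)$.

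**Corollary.** *Let $U$ be a hyperbolic curve over $k$, and $U'$ a hyperbolic curve over any algebraically closed field $\Omega\supset k$. Suppose the same finite groups occur as Galois groups of tame covers of $U$ and of $U'$. Then $U'$ is the base change to $\Omega$ of a Frobenius twist of $U$.*

We do not treat pairs of curves neither of which is defined over $k$.

Theorem A is deduced from the following statement by means of Jordan's theorem on finite linear groups.

**Theorem B.** *Let $X$ be a smooth proper curve of genus $g\ge3$ over $k$. Put $\pi=\pi_1(X)$ and $T_s=\pi^{\rm ab}\otimes\mathbb Z_s$. For every prime $s_0$, the map*
$$\operatorname{Out}(\pi)\longrightarrow\prod_{s\ne p,s_0}GL(T_s)$$
*is injective.*

**Method.** As in earlier work, we use Raynaud's theta divisors. The basic difficulty is that $\pi$ does not see whether a point $z$ lies on such a divisor. It sees only whether some $p^iz$ does. In §3 we construct points on a divisor all of whose multiples $p^iz$ avoid a given subset of codimension two. These points detect the field of definition of the divisor. In §§4–5 we show that, after a suitable twist, theta divisors have controlled components and separate representations. In §6 we deduce that an automorphism in the kernel in Theorem B commutes with a power of Frobenius.

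Section 3 adapts a Galois-conjugation trick of Boxall [Bo]. The use of incidences to detect fields of definition was suggested by [BKT].

**Anabelian results used.**

**(F1)** (Mochizuki [Mo]; see [ST, Theorem A].) Every isomorphism between the arithmetic fundamental groups of proper hyperbolic curves over finite fields arises from an isomorphism of their universal covers lying over an isomorphism of the curves as schemes.

Geometric fundamental groups of such curves are centre-free. So if $X_1,X_2$ are defined over $\mathbb F_q$, a Frobenius-equivariant outer isomorphism $\pi_1(X_{1,k})\to\pi_1(X_{2,k})$ is induced by an isomorphism of schemes $X_{1,k}\to X_{2,k}$.

**(F2)** (Tamagawa [T1, §1], [T3, Theorem 0.1].) The genus of a hyperbolic curve over $k$ is determined by its étale fundamental group, and also by its tame fundamental group.

**(F3)** (Stix [St].) For a non-isotrivial hyperbolic curve $U$ over a finitely generated field $K$ of characteristic $p$, the centralizer of the Galois image in $\operatorname{Out}\pi_1^{\rm t}(U_{\overline K})$ is finite. This is used only for the Corollary.

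## 2. Preliminaries

In §§2–6, $X$, $\pi$ and $T_s$ are as in Theorem B. We fix a model of $X$ over $\mathbb F_q$, with arithmetic fundamental group $\Pi$. Let $J$ be the Jacobian and $\theta\in NS(J)$ its principal polarization. We write line bundles additively when they are viewed as points of $J$. The group $\pi$ is topologically finitely generated, so $\operatorname{Out}(\pi)$ is profinite.

We use three standard facts.

**(S1)** For a smooth proper curve $Y$ of genus at least $2$, the group $\operatorname{Aut}_k(Y)$ acts faithfully on $J_Y[s]$ for every odd prime $s\neq p$ (Serre's lemma).

**(S2)** If $Y\to X$ is étale and Galois with group $H$, then $\mathbb Z[H]\to\operatorname{End}(J_Y)$ is injective. Indeed, $H^1(Y,\mathbb Q_s)$ contains the regular representation by the Lefschetz formula.

**(S3)** The action on the groups $H^2(\pi,\mathbb Z_s)=\mathbb Z_s(-1)$ defines a character $\operatorname{Out}(\pi)\to\prod_{s\ne p}\mathbb Z_s^\times$. It is injective on $\operatorname{Gal}(k/\mathbb F_q)$.

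### Theta divisors and representations

For a vector bundle $E$ on $X$ with $\chi(E)=0$, put
$$\Theta(E)=\{L\in J: H^0(E\otimes L)\ne0\},$$
with its determinantal scheme structure. This is either $J$ or a divisor of class $\operatorname{rk}(E)\,\theta$ [R1, 1.8.1].

Let $F$ be the absolute Frobenius and $B=F_*\mathcal O_X/\mathcal O_X$. This bundle has rank $p-1$ and $\chi(B)=0$, and its formation commutes with étale pullback. For every curve of genus at least $2$, the locus $\Theta(B)$ is a divisor [R1, 4.1.1] and $B$ is stable [Jo].

A *representation* means a continuous finite-dimensional representation over $k$. A representation $\rho$ of $\pi$ defines a vector bundle $V_\rho$ by étale descent. This identifies characters of $\pi$ with points of $J(k)$ of order prime to $p$. Put
$$E_\rho=B\otimes V_\rho,\qquad \Theta_\rho=\Theta(E_\rho).$$
Let $\rho^{[i]}$, for $i\ge0$, be obtained by raising all matrix entries to the power $p^i$. There are finitely many such twists, and $F^*V_\rho=V_{\rho^{[1]}}$.

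Call $\rho$ *ordinary* if all the bundles $E_{\rho^{[i]}}$ are acyclic. Thus, for a character $z$,
$$\rho\otimes z\text{ is not ordinary}\iff p^iz\in\Theta_{\rho^{[i]}}\text{ for some }i\ge 0.\tag{1}$$

**Lemma 2.1.** *A representation $\rho$ is ordinary if and only if $h^1(\pi,\rho)-h^0(\pi,\rho)=(g-1)\dim\rho$. Hence $\operatorname{Aut}(\pi)$ preserves ordinariness.*

*Proof.* Consider $0\to V_\rho\to F_*V_{\rho^{[1]}}\to E_\rho\to0$. Since $H^0(V_\rho)=\rho^\pi$, Frobenius is bijective on $H^0$, and
$$h^1(V_\rho)=(g-1)\dim\rho+h^0(\pi,\rho).$$
Suppose $\rho$ is defined over $\mathbb F_{p^t}$. Then $\rho$ is ordinary exactly when $F^t$ is bijective on $H^1(V_\rho)$. By the Artin–Schreier sequence, $h^1(\pi,\rho)$ is the dimension of the largest subspace on which $F^t$ is bijective. ∎

**Lemma 2.2.** *Let $L$ be a line bundle of degree $0$. A subbundle $G\subset E_\rho\otimes L$ with $\chi(G)\ge0$ equals $E_{\rho'}\otimes L$ for a subrepresentation $\rho'\subset\rho$. The same holds over any algebraically closed extension of $k$.*

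*Proof.* On a Galois cover $Y$ trivializing $\rho$, the bundle $E_\rho\otimes L$ becomes a sum of copies of the stable bundle $B_Y\otimes L$, which has $\chi=0$. So $G$ becomes $B_Y\otimes L\otimes W$ for a subspace $W\subset\rho$. This subspace is Galois-stable. ∎

The group $\mathcal A=\operatorname{Aut}(\pi)\times\operatorname{Gal}(k/\mathbb F_p)$ acts on representations of open subgroups of $\pi$ by
$$(\beta,\gamma)\rho=\gamma\circ\rho\circ\beta^{-1}.$$
We let $\Pi$ act through the natural map $\Pi\to\mathcal A$, so it acts on the coefficients as well. By transport of structure, $V_{\sigma\rho}$ is then the Galois conjugate $\sigma V_\rho$. Hence $\Theta_{\sigma\rho}=\sigma\Theta_\rho$.

### Torsion points

Call a subfield $K\subset k$ *big* if $\operatorname{Gal}(k/K)$ has only finitely many nontrivial Sylow subgroups. A big field is infinite. By Lang–Weil, every geometrically irreducible scheme of finite type over it has a rational point.

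**Lemma 2.3.** *Let $A$ be an abelian variety over $K\subset k$.*

*(a) If the $s$-Sylow subgroup of $\operatorname{Gal}(k/K)$ is nontrivial, then $A(K)[s^\infty]$ is finite. Otherwise it is divisible.*

*(b) Suppose $K$ is big, and let $S_0$ be a finite set of primes. There is a finite set $S$ of primes, disjoint from $S_0$, such that $A(K)[S^\infty]$ is divisible and Zariski dense. If $A$ is $K$-simple, one prime suffices.*

*Proof.* (a) The group $A(k)[s^\infty]$ is rational over the $\mathbb Z_s$-extension of some finite field. In the first case this extension meets $K$ in a finite field. In the second case we are taking the invariants of a divisible $s$-group under a group of order prime to $s$.

(b) We may assume that $A$ is simple and that $S_0$ contains all primes with nontrivial Sylow subgroup. Choose a big field of definition $K_0\subset K$ of $A$ whose Galois group has nontrivial Sylow subgroups at all primes in $S_0$. Then $A(K_0)$ is infinite and its $S_0$-primary part is finite. So it has a point of prime order $s\notin S_0$. The group $A(K)[s^\infty]$ is then nonzero and divisible, and it is dense by simplicity. ∎

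Call a subset of an abelian group *thin* if it lies in finitely many cosets of subgroups of infinite index. By B. H. Neumann's lemma, if a group is the union of a thin set and finitely many subgroups, then one of these subgroups has finite index. In particular the whole group is not thin.

**Lemma 2.4** (Boxall). *Let $A/k$ be an abelian variety and $Z\subsetneq A$ a closed subset. Let $S$ be a finite set of primes not containing $p$, and $\Gamma\subset A[S^\infty]$ a Zariski dense subgroup. Then $\{x\in\Gamma: p^ix\in Z\text{ for some }i\ge0\}$ is thin.*

*Proof.* We recall why an irreducible subvariety $Y$ with dense $S$-primary torsion is a coset. Dividing by its stabilizer, we may assume that the stabilizer is trivial. Put $m=\prod_{s\in S}s$, and work over a finite field over which $Y$ and all points of $A[m^2]$ are rational.

Every non-rational $x\in A[S^\infty]$ has a conjugate $x+a$ with $0\ne a\in A[m]$. To see this, choose $s\in S$ such that a generator $\gamma$ of the $s$-Sylow subgroup of the Galois group moves $x$. Take the last power $\delta=\gamma^{s^j}$ that moves $x$. On the $s$-primary part, $\delta^s-1$ is $s(\delta-1)$ times a unit, so $a=\delta x-x$ has order $s$.

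Thus almost all $S$-primary points of $Y$ lie in the proper closed subsets $Y\cap(Y-a)$, and $Y$ is a point.

Since $A(k)$ is torsion, it follows that $Z\cap A[S^\infty]$ lies in finitely many proper algebraic subgroups. Each meets $\Gamma$ in a subgroup of infinite index. Finally, $x$ is a multiple of $p^ix$. ∎

## 3. Points whose multiples avoid a closed set

**Lemma 3.1.** *Let $K$ be big, $A/K$ an abelian variety, and $Z\subsetneq A$ a closed subset. Let $\varphi:W\to A$ be a dominant morphism from a geometrically irreducible $K$-variety. Then there is $w\in W(K)$ with $p^i\varphi(w)\notin Z$ for all $i\ge0$.*

*Proof.* **Reduction to simple $A$.** Suppose $0\ne A_1\subsetneq A$ is a $K$-simple subvariety. After shrinking $W$, factor $W\to A/A_1$ through a variety $W_0$ whose function field is the separable closure of $K(A/A_1)$ in $K(W)$. After shrinking $W_0$, every fibre of $W\to W_0$ is geometrically irreducible and dominates the corresponding coset of $A_1$.

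The cosets contained in $Z$ form a proper closed subset of $A/A_1$. By induction on the dimension, there is $w_0\in W_0(K)$, lying over a coset $b+A_1$ with $b\in A(K)$, such that no $p^ib+A_1$ is contained in $Z$. Now apply the simple case to the fibre over $w_0$, the map $\varphi-b$, and the closed set $A_1\cap\bigcup_i(Z-p^ib)$. This union is finite because $b$ is torsion.

**Further reductions.** Let $A$ be $K$-simple. After enlarging $Z$, we may replace $W$ by the normalization of $A$ in the separable closure of $K(A)$ in $K(W)$. This is allowed because geometrically irreducible fibres have $K$-points.

By Serre–Lang, the maximal étale subcover of $W\to A$ is an isogeny followed by a translation. Replace $A$ by this subcover and modify $Z$ as above. We may then assume that $W_k\to A_k$ has no nontrivial étale subcover. Let $\Delta\subset A_k$ be its branch divisor.

**A torsion point with many conjugates.** The points $a$ for which $\Delta$ and $\Delta+a$ share a component lie in finitely many cosets of proper algebraic subgroups. By simplicity, only finitely many of them are $K$-rational. By Lemma 2.3, there is a prime $s\ne p$, with trivial Sylow subgroup in $\operatorname{Gal}(k/K)$, such that $\Gamma=A(K)[s^\infty]$ is nonzero and contains no such point other than $0$.

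A subgroup $\mathbb Q_s/\mathbb Z_s\subset\Gamma$ is Zariski dense, so the translates of $Z$ by it have empty intersection. By noetherianity there is $a\in\Gamma$ such that $Z$ contains no coset of $\langle a\rangle$.

Choose $K_0\subset K$ with $\operatorname{Gal}(K/K_0)=\overline{\langle\gamma\rangle}\cong\mathbb Z_s$, over which $A,W,\varphi,Z$ and $a$ are defined. The endomorphism $\gamma-1$ of the divisible group $\Gamma$ has finite kernel, so it is surjective. Choose $x\in\Gamma$ with $\gamma x=x+a$. The $K_0$-conjugates of $x$ are the points of $x+\langle a\rangle$.

For any $y\in A(K_0)$, the conjugates of $p^i(y+x)$ form a coset of $\langle a\rangle$. Hence $p^i(y+x)\notin Z$ for all $i$. It remains to find $y\in A(K_0)$ with $y+x\in\varphi(W(K))$.

**Finding $y$.** Put $K_1=K_0(x)$ and consider the $K_0$-scheme
$$V=\{(y,w)\in A\times\operatorname{Res}_{K_1/K_0}W:\ \varphi(w)=y+x\}.$$
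Over $k$ this is the fibre product over $A$ of the covers $\varphi-x-a':W\to A$, for $a'\in\langle a\rangle$. No two of their branch divisors share a component.

Work over the complement of all these branch divisors. The normal subgroup generated by inertia along one of them acts trivially on the fibres of the other covers. It acts transitively on the fibre of its own cover, by purity and the absence of étale subcovers. So the monodromy is transitive on the product of the fibres. Hence $V$ has a geometrically irreducible open subscheme over $K_0$, and this has a $K_0$-point. ∎

**Proposition 3.2.** *Let $\ell$ be any prime, and let $\sigma$ generate the $\ell$-Sylow subgroup of $\operatorname{Gal}(k/\mathbb F_q)$. Let $\Theta$ be a $\sigma$-invariant effective divisor on $J$ of class $e\theta$, with $e>0$, all of whose components have class in $\mathbb Z\theta$. Let $Z\subset J$ be closed of codimension at least $2$, and let $m_0\ge1$.*

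*Then there is $z\in\Theta(k)$, fixed by $\sigma^{e^2}$ and of order prime to $m_0$, such that $p^iz\notin Z$ for all $i\ge0$.*

*Proof.* We may assume that $Z$ is defined over $\mathbb F_q$. Group the components of $\Theta$ into $\sigma$-orbits. Comparing classes, we find a component $D$, of class $a\theta$ and with orbit of length $o$, such that $v_\ell(oa)\le v_\ell(e)$.

For $m\geq1$, let $d=d(m)$ be the number of irreducible components of $[m]^{-1}D$. They are permuted transitively by $J[m](k)$. Dividing by their common stabilizer and by the connected part of $J[m]$ gives an étale isogeny $\lambda:J'\to J$ of degree $d$, with $\lambda^*D$ a sum of $d$ translates of one divisor $D'$. Euler characteristics give $da^g=d^g\chi(\mathcal O(D'))$. Thus $d^{g-1}\mid a^g$, and so $d\mid a^2$.

Choose a power $m$ of $m_0$ with $d(m)$ maximal. The preimage under $[m]$ of the orbit of $D$ has $od$ components, and $v_\ell(od)\le v_\ell(e^2)$. All $\sigma$-orbits have $\ell$-power length. So one of these components, say $D_0$, is fixed by $\sigma^{e^2}$. It is ample, and by maximality its preimage under every power of $m_0$ is irreducible.

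Choose $n\in\{g-1,g\}$ prime to $\ell$. Then $g/2<n\le g$. Choose big fields $\mathbb F_q\subset K\subset K'$ with $[K':K]=n$ such that:

- $K'$ is fixed by $\sigma^{e^2}$, and $D_0$ is defined over $K'$;
- $\operatorname{Gal}(k/K')$ has nontrivial Sylow subgroups at all primes dividing $m_0$.

By Lemma 2.3, some power $m'$ of $m_0$ kills the $m_0$-primary part of $J(K')$. Put $D_1=[m']^{-1}D_0$ and $Z_1=[mm']^{-1}Z$, with their reduced structures. Consider
$$W=\operatorname{Res}_{K'/K}D_1\longrightarrow A=(\operatorname{Res}_{K'/K}J)/J.$$
This map is surjective, because any $n\le g$ ample divisors on $J$ meet. The image of $\operatorname{Res}_{K'/K}Z_1$ in $A$ is a proper closed subset, because
$$n(g-2)<(n-1)g=\dim A.$$
Lemma 3.1 gives $z_1\in D_1(K')$ with $p^iz_1\notin Z_1$ for all $i$. Take $z=mm'z_1$. ∎

## 4. Components of twisted theta divisors

Fix a prime $r\ne p$. For a power $N$ of $r$, let $f:X_N\to X$ be the Galois cover with group $H=\pi^{\rm ab}/N$, and let $J_N$ be its Jacobian. We have $f_*\mathcal O=\bigoplus_{a\in J[N]}a$. If $\chi(E)=0$, the projection formula gives
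$$(f^*)^{-1}\Theta(f^*E)=\bigcup_{a\in J[N]}(\Theta(E)-a),\qquad \Theta(E\otimes f_*M)=\{L: M+f^*L\in\Theta(f^*E)\}.\tag{2}$$

**Proposition 4.1.** *Suppose $\Theta(E)\ne J$. For all large $N$, and all $M$ in a dense open subset of $J_N$, the locus $\Theta(E\otimes f_*M)$ is a divisor all of whose components have class in $\mathbb Z\theta$. In particular these components are ample.*

*Proof.* By (2), $\Theta(f^*E)$ is a divisor. It is $H$-invariant. Let $\mathcal D$ be a component, and let $\mathcal D^+$ be the sum of its distinct $H$-conjugates. The class of $\mathcal D^+$ corresponds to a Rosati-symmetric $u\in\operatorname{End}(J_N)$ that commutes with $H$ and satisfies $0\le u\le\operatorname{rk}E$.

The endomorphism $u$ preserves $f^*J\cong J/J[N]\cong J$. So $uf^*=f^*\bar u$ for some $\bar u\in\operatorname{End}(J)$. The pullback of $\mathcal D^+$ to $J$ corresponds to $f_*uf^*=|H|\bar u$. Hence $\bar u$ is symmetric, $f_*u=\bar uf_*$, and $0\le\bar u\le\operatorname{rk}E$. In particular $\bar u$ lies in a finite set independent of $N$.

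*Claim. Every primitive vector $x\in T_r$ is an eigenvector of $\bar u$ modulo $N$.*

Lift $x$ to $\xi\in\pi$. Its image generates a cyclic subgroup $C\subset H$ of order $N$. Let $h:X_N\to X_N/C$ be the quotient map. Let $T'$ and $T''$ be the $r$-adic first homology groups of $X_N$ and $X_N/C$, with their unimodular alternating forms. Put $\nu=\sum_{c\in C}c=h^*h_*$.

By covering theory, $\Lambda=h_*T'$ has index $N$ in $T''$. Since $h^*$ is adjoint to $h_*$, we have
$$T'^C=h^*\Lambda^\vee,\qquad \nu T'=h^*\Lambda,$$
where $\Lambda^\vee$ is the dual lattice. So $T'^C/\nu T'\cong\Lambda^\vee/\Lambda$ has order $N^2$. The form $\frac1N\langle\ ,\ \rangle$ induces a perfect $\mathbb Q_r/\mathbb Z_r$-valued pairing on this group.

Let $y\in T'^C$ be the class of $\xi^N$. Then $f_*y=Nx$, whereas $f_*(\nu T')\subset N^2T_r$. So $y$ has order $N$ in $T'^C/\nu T'$, and $\langle y\rangle$ is its own orthogonal complement. Since $u$ is self-adjoint and the form is alternating, $\langle uy,y\rangle=0$. Therefore $uy\in cy+\nu T'$ for some integer $c$. Applying $f_*$ gives $N\bar ux\equiv cNx\pmod{N^2}$. This proves the claim.

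A fixed non-scalar endomorphism violates the claim for large $N$. So for large $N$ the endomorphism $\bar u$ is scalar. All $H$-conjugates of $\mathcal D$ have the same pullback class on $J$, so that class lies in $\mathbb Q\theta$.

Finally, $\{(L,M):M+f^*L\in\mathcal D\}\cong J\times\mathcal D$ is irreducible. The components of its geometric generic fibre over $J_N$ are therefore conjugate over $k(J_N)$, and so have the same class in $NS(J)$. This class lies in $\mathbb Q\theta\cap NS(J)=\mathbb Z\theta$. The conclusion spreads out to a dense open subset of $J_N$. ∎

## 5. Twisted theta divisors separate representations

**Proposition 5.1.** *Let $\rho_1,\rho_2$ be representations of $\pi$ such that each $\Theta_{\rho_j}$ is a divisor all of whose components are ample. Suppose that, for every character $c$ of $r$-power order, $\rho_1$ and $\rho_2\otimes c$ have no common composition factor.*

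*Then for all large $N$, and all $M$ in a dense open subset of $J_N$, the intersection*
$$\Theta(E_{\rho_1}\otimes f_*M)\cap\Theta(E_{\rho_2}\otimes f_*M)$$
*has codimension at least $2$ in $J$.*

We shall compute leading terms of local equations of the divisors $\Theta(f^*E_{\rho_j})$. We first study the linear maps that occur in them.

Let $\Omega\supset k$ be algebraically closed, and fix $L\in J(\Omega)\setminus J(k)$. A *cycle* of length $m\geq2$ consists of:

- distinct points $P_1,\dots,P_m\in X(\Omega)$;
- line bundles $a_1,\dots,a_m$ of degree $0$, with a trivialization of their tensor product;
- for each $i$, a local section $\phi_i$ of $a_i$ with a pole of order exactly one at $P_i$.

Write $a_I=\bigotimes_{i\in I}a_i$. Let $E$ be a bundle such that $E\otimes L\otimes a_I$ is acyclic for every nonempty proper subset $I\subset\{1,\dots,m\}$.

Start with $u_0\in H^0(E\otimes L)$. For $1\le i<m$, let $u_i$ be the unique rational section of $E\otimes L\otimes a_{\{1,\dots,i\}}$ that is regular away from $P_i$ and has the same polar part at $P_i$ as $\phi_iu_{i-1}$. Let $w(u_0)\in H^1(E\otimes L)$ be the class of the polar part of $\phi_mu_{m-1}$ at $P_m$.

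Any ordering $o$ of the indices gives a map $w_o$ in the same way. Put
$$W_E=\sum_o w_o:\ H^0(E\otimes L)\to H^1(E\otimes L).$$

**Lemma 5.2.** *Let $\rho_1\not\cong\rho_2$ be irreducible, and put $E_j=E_{\rho_j}$. Suppose each $\Theta(E_j)$ is a divisor all of whose components are ample. Let $\lambda$ be a nonzero linear form on*
$$\bigoplus_{j=1,2}\operatorname{Hom}\big(H^0(E_j\otimes L),H^1(E_j\otimes L)\big).$$
*Then there are $m\ge2$ and distinct points $P_1,\dots,P_m$, outside any prescribed finite set, such that $\lambda(W_{E_1},W_{E_2})\ne0$ for all $(a_i)$ in a dense open subset of $\{\sum a_i=0\}\subset J^m$.*

*Proof.* Put $E=\bigoplus_jE_j\otimes H^0(E_j\otimes L)^*$, and let $u_0\in H^0(E\otimes L)$ be the tautological section. Then $W_E(u_0)=(W_{E_1},W_{E_2})$. By Serre duality, $\lambda$ corresponds to a nonzero map $t:E\otimes L\to\omega_X$, and
$$\lambda(w(u_0))=\operatorname{Res}_{P_m}\big(\phi_m\,t(u_{m-1})\big).$$
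All points below are taken outside the prescribed finite set.

**Step 1: some $\lambda(w(u_0))$ is nonzero.** Choose $b\in J$ such that $E'=E\otimes L\otimes b$ is acyclic. Take $a_1=b$, $a_m=-b$, and the other $a_i$ trivial. The map $w$ for the standard ordering is then defined.

Each sequence $\mathbf P=(P_1,\dots,P_i)$ of distinct points gives a rational section $u_{\mathbf P}=u_i$ of $E'$, well defined up to a nonzero scalar. Let $G\subset E'$ be the subbundle generically spanned by all of these sections.

Finitely many of the $u_{\mathbf P}$ span the fibre $G|_P$ for almost every $P$. The corresponding sections $u_{(\mathbf P,P)}$ lie in $H^0(G(P))$ and realize all simple polar parts of $G$ at $P$. Hence $h^0(G(D))\ge\deg D\cdot\operatorname{rk}G$ for reduced divisors $D$ of arbitrarily large degree. By Riemann–Roch, $\chi(G)\ge0$.

By Lemma 2.2 and the hypothesis $\rho_1\not\cong\rho_2$,
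$$G=\bigoplus_jE_j\otimes L\otimes b\otimes W_j$$
for subspaces $W_j\subset H^0(E_j\otimes L)^*$. The polar parts of the sections $u_{(P)}$ show that $u_0$ is a section of $G\otimes b^{-1}$. Since $u_0$ is tautological, $G=E'$.

So $t(u_{\mathbf P})\neq0$ for some $\mathbf P$. A general last point $P_m$ then gives $\lambda(w(u_0))\ne0$.

**Step 2: the other orderings do not cancel this term.** Fix these points and let the $a_i$ vary. Use the coordinates $b_i=a_1+\dots+a_i$, for $1\le i<m$.

Each $v_o=\lambda(w_o(u_0))$ is linear in the polar part of each $\phi_i$. So all the $v_o$ are rational sections of the same line bundle $\mathcal N=\boxtimes_i\,\mathcal N_i$ on $J^{m-1}$. Here $\mathcal N_i$ has fibre $b_i|_{P_{i+1}}\otimes b_i^{-1}|_{P_i}$ at $b_i$. It is a nontrivial element of $\operatorname{Pic}^0(J)$, so $H^0(J,\mathcal N_i)=0$.

Put $\Theta'=\Theta(E)-L$. The section $v_o$ is regular away from the divisors $\{a_I\in\Theta'\}$, where $I$ runs over the nonempty proper initial segments of $o$. In particular, the term $v$ for the standard ordering is a nonzero element of $\bigotimes_iH^0(J\setminus\Theta',\mathcal N_i)$.

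Each tensor factor injects into the sum of its spaces of polar parts at the generic points of $\Theta'$. So there are components $D_1,\dots,D_{m-1}$ of $\Theta'$ such that $v$ has nonzero image in the tensor product of the spaces of polar parts along the $D_i$. That tensor product is filtered by copies of the domain $\bigotimes_i\Omega(D_i)$. It therefore injects into its localization at the generic point of $\prod D_i$.

Let $\mathcal O$ be the local ring at that point, trivialize $\mathcal N$ there, and let $z_i$ be a local equation of $D_i$. We have shown that
$$v\notin\mathcal R:=\sum_i\mathcal O\Big[\prod_{j\ne i}z_j^{-1}\Big].$$

Suppose the nonempty proper subset $I$ is not of the form $\{1,\dots,i\}$. We claim that $\{a_I\in\Theta'\}$ does not contain $\prod D_i$. Write $a_I$ as a combination of the $b_i$ with coefficients $0,\pm1$.

- If at least two coefficients are nonzero, then $a_I$ maps $\prod D_i$ onto $J$, because the $D_i$ are ample.
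- Otherwise $a_I=-b_i$ for some $i$. A containment would make both $L+D_i$ and $L-D_i$ components of $\Theta(E)$, and these are defined over $k$. Translation by $2L$ would then carry one ample divisor defined over $k$ to another. This forces $L\in J(k)$, a contradiction.

For a nonstandard ordering $o$, some $\{1,\dots,i\}$ is not an initial segment of $o$. By the claim, $v_o\in\mathcal R$. Hence $\sum_ov_o\ne0$. ∎

*Proof of Proposition 5.1.* The theta locus of an extension of bundles with $\chi=0$ is the union of their theta loci. So we may assume that $\rho_1$ and $\rho_2$ are irreducible. Put $E_j=E_{\rho_j}$ and $\widetilde\Theta_j=\Theta(f^*E_j)$.

By (2), it suffices to show that no common component of $\widetilde\Theta_1$ and $\widetilde\Theta_2$ meets $f^*J$. Indeed, a general coset of $f^*J$ then misses the common components and meets the rest of the intersection in codimension at least $2$.

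A common component meeting $f^*J$ contains $f^*D$ for one of the finitely many components $D$ of $\Theta(E_1)$. Fix $D$, and let $L\in J(\Omega)$ be its geometric generic point. We show that, for large $N$, no common component passes through $f^*L$.

**Choice of cycles.** The sets
$$C_j=\{c\in J[r^\infty]:L+c\in\Theta(E_j)\}=\{c\in J[r^\infty]:D+c\subset\Theta(E_j)\}$$
are finite, because $D$ is ample. We have $0\in C_1$. We may assume $C_2\neq\emptyset$, since otherwise $f^*L\notin\widetilde\Theta_2$. For $c\in C_j$, put $E_{j,c}=E_{\rho_j\otimes c}$ and
$$\mathcal H_{j,c}=\operatorname{Hom}\big(H^0(E_{j,c}\otimes L),H^1(E_{j,c}\otimes L)\big).$$

The group $J[r^\infty]$ is Zariski dense. Applying Lemma 5.2 repeatedly, choose finitely many cycles, indexed by $\mu$, with disjoint sets of points and all $a_i\in J[r^\infty]$, so that the following hold.

1. For each $(c_1,c_2)\in C_1\times C_2$, the pairs $(W^\mu_{E_{1,c_1}},W^\mu_{E_{2,c_2}})$ span $\mathcal H_{1,c_1}\oplus\mathcal H_{2,c_2}$.
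2. Suppose a cycle has length $m$, and $n_1,\dots,n_m\ge0$ are not all equal and have sum at most $m$. Then $\sum n_ia_i$ lies outside the finite group generated by $C_1$, $C_2$ and the line bundles of the earlier cycles.

Condition 2 is a dense open condition on each new cycle. It also ensures that all the maps $W^\mu_{E_{j,c}}$ are defined. Let $N$ be any power of $r$ killing $C_1$, $C_2$ and all the $a_i$.

**A formal family of line bundles.** Let $i$ now run over the indices of all the cycles, and put $R=\Omega[[(\epsilon_i)_i]]$. Since $a_i\subset f_*\mathcal O$, we may regard $\phi_i$ as a rational function on $X_N$. Reglue the trivial bundle along each $f^{-1}(P_i)$ by $1+\epsilon_i\phi_i$. This gives a formal deformation of $f^*L$, hence a local homomorphism $\mathcal O_{J_N,f^*L}\to R$.

Put $\mathcal E=\bigoplus_{a\in J[N]}E_j\otimes L\otimes a$. Its cohomology is computed by the polar-part map
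$$d:H^0(X\setminus\{P_i\}_i,\mathcal E)\to\bigoplus_i\mathcal E(\infty P_i)/\mathcal E.$$
The cohomology of the deformation is computed by $d+\sum\epsilon_id_i$, where $d_i(u)$ is the polar part of $\phi_iu$ at $P_i$. For the grading by $J[N]$, the map $d$ has degree $0$ and $d_i$ has degree $a_i$.

Choose graded complements to $\ker d$ and $\operatorname{im}d$, and let $d^-$ be the resulting partial inverse of $d$. Eliminating the invertible block gives the square matrix
$$M_j=\sum_{n\ge1}(-1)^{n-1}\sum_{i_1,\dots,i_n}\epsilon_{i_1}\cdots\epsilon_{i_n}\;d_{i_n}d^-\cdots d^-d_{i_1}:\ \ker d\otimes R\to\operatorname{coker}d\otimes R.$$
Up to a unit, $\det M_j$ is the image in $R$ of a local equation of $\widetilde\Theta_j$.

**Leading terms.** Give $\epsilon_i$ weight $1/m$ if it belongs to a cycle of length $m$. Let $\eta_\mu$ be the product of the variables of the cycle $\mu$, so that $\eta_\mu$ has weight $1$.

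The spaces $\ker d$ and $\operatorname{coker}d$ are concentrated in the degrees $c\in C_j$. So a monomial $\prod\epsilon_i^{n_i}$ can occur in $M_j$ only if $\sum n_ia_i\in C_j-C_j$. Apply condition 2 to the cycles in reverse order. It shows that the only monomials of weight at most $1$ that can occur are the $\eta_\mu$.

The coefficient of $\eta_\mu$ is block diagonal. By definition its blocks are $\pm W^\mu_{E_{j,c}}$, with a sign depending only on $\mu$. Thus the lowest-weight form of $\det M_j$ is
$$\Phi_j=\prod_{c\in C_j}\det\Big(\sum_\mu\pm\eta_\mu W^\mu_{E_{j,c}}\Big).$$

By condition 1, a factor of $\Phi_1$ and a factor of $\Phi_2$ are generic determinants in independent sets of linear forms. So $\Phi_1$ and $\Phi_2$ are nonzero and coprime in $\Omega[\eta]$. They remain coprime in the flat extension $\Omega[\epsilon]$.

A common component through $f^*L$ would give a common non-unit factor of $\det M_1$ and $\det M_2$. Its lowest-weight form would be a nonconstant common factor of $\Phi_1$ and $\Phi_2$, which is impossible. ∎

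## 6. Proof of Theorem B

Let $\beta\in\operatorname{Aut}(\pi)$ act trivially on $T_s$ for all $s\ne p,s_0$. Then $\beta$ fixes every character of order prime to $ps_0$.

Fix distinct primes $r_1,r_2\ne p$, and enlarge $\mathbb F_q$ so that all points of $J[r_1r_2]$ are rational. Put $\kappa=(p-1)^2$. Let $\ell$ be any prime, possibly $p$, and let $\sigma$ generate the $\ell$-Sylow subgroup of $\operatorname{Gal}(k/\mathbb F_q)$. We shall show that $\beta$ commutes with $\sigma^\kappa$ in $\operatorname{Out}(\pi)$.

Choose $r\in\{r_1,r_2\}$ different from $\ell$. Let $\pi_{(r)}$ be the kernel of the map from $\pi$ to its maximal pro-$r$ quotient. A pro-$\ell$ lift of $\sigma$ acts trivially on $\pi^{\rm ab}/r$, hence on $\pi/\pi_{(r)}$. Also $\sigma$ fixes $\mu_{r^\infty}$. Therefore
$$\sigma\psi\cong\psi\quad\text{for every representation }\psi\text{ of }\pi/\pi_{(r)}.\tag{3}$$

**Proposition 6.1.** *Let $\rho$ be an ordinary representation of dimension prime to $\ell$, with $\sigma\rho\cong\rho$. Then the restrictions of $\beta\rho$ and $\sigma^\kappa\beta\rho$ to $\pi_{(r)}$ have a common composition factor.*

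*Proof.* Suppose they do not. Put $\rho_1=\beta\rho$ and $\rho_2=\sigma^\kappa\rho_1$. Both are ordinary, so all their Frobenius twists have theta divisors.

Let $\mathcal U\subset J_N$ be dense and open. The subgroup $\pi_1(X_N)$ is characteristic, so $\beta$ acts on the character group $J_N[r^\infty]$. By Lemma 2.4 and Neumann's lemma, there is $x\in J_N[r^\infty]$ such that all $p^ix$ and all $p^i\beta x$ lie in $\mathcal U$. The induced representation $\psi=\operatorname{Ind}x$ factors through $\pi/\pi_{(r)}$ and has $r$-power dimension. All the bundles $V_{\psi^{[i]}}$ and $V_{(\beta\psi)^{[i]}}$ have the form $f_*M$ with $M\in\mathcal U$.

We use this construction twice. First, Proposition 4.1 gives $\psi'$ such that all Frobenius twists of $\rho\otimes\psi'$ and of the $\rho_j\otimes\beta\psi'$ have theta divisors with ample components. Next, apply Propositions 4.1 and 5.1 to these finitely many representations to obtain $\psi''$. The hypothesis on composition factors in Proposition 5.1 holds by our supposition. The representation $\psi=\psi'\otimes\psi''$ then has the following properties.

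- The locus $\Theta_{\rho\otimes\psi}$ is a divisor whose components have class in $\mathbb Z\theta$.
- The closed set $Z=\bigcup_i\big(\Theta_{(\rho_1\otimes\beta\psi)^{[i]}}\cap\Theta_{(\rho_2\otimes\beta\psi)^{[i]}}\big)$ has codimension at least $2$.

By (3), $\Theta_{\rho\otimes\psi}$ is $\sigma$-invariant. Its class is $e\theta$ with $v_\ell(e)=v_\ell(p-1)$. Proposition 3.2 gives $z\in\Theta_{\rho\otimes\psi}$, fixed by $\sigma^\kappa$ and of order prime to $ps_0$, with $p^iz\notin Z$ for all $i$.

The representation $\rho\otimes\psi\otimes z$ is not ordinary. Since $\beta z=z$, Lemma 2.1 shows that $\rho_1\otimes\beta\psi\otimes z$ is not ordinary either. By (1), there is $i$ with
$$p^iz\in\Theta_{(\rho_1\otimes\beta\psi)^{[i]}}.$$
Apply $\sigma^\kappa$, which fixes $z$ and $\beta\psi$. We get $p^iz\in\Theta_{(\rho_2\otimes\beta\psi)^{[i]}}$. So $p^iz\in Z$, a contradiction. ∎

**Proposition 6.2.** *The elements $\beta$ and $\sigma^\kappa$ commute in $\operatorname{Out}(\pi)$.*

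*Proof.* Let $\mathcal Q$ be an $\ell$-Sylow subgroup of $\Pi$, and put $\mathcal P=\mathcal Q\cap\pi$. Lift $\sigma$ to $\mathcal Q$, and put $\tau=\beta^{-1}\sigma^\kappa\beta\in\mathcal A$. Fix an open characteristic subgroup $\pi'\subset\pi$.

For primes $s\equiv1+\ell^2\pmod{\ell^3}$ different from $p$, the $\ell$-part of $|GL(\pi'^{\rm ab}/s)|$ is independent of $s$. Choose such a prime $s$ larger than this number. Write
$$V=\pi'^{\rm ab}/s=\pi'/\pi'',\qquad H=\pi/\pi''.$$

Let $K$ be the fixed field of $\sigma$. The group $\pi''\mathcal Q$ defines a geometrically connected étale cover $Y\to X$ over $K$, of degree prime to $\ell$. Its geometric fundamental group is $\pi''\mathcal P$. By Lemma 2.3, choose a finite set $S$ of primes, not containing $p,\ell,r$, such that $\Gamma=J_Y(K)[S^\infty]$ is divisible and dense in $J_Y$. Since $\ell\notin S$, restriction identifies $\Gamma$ with the group of all $\mathcal Q$-fixed $S$-primary characters of $\pi''$.

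By Raynaud's theorem for $Y$ and Lemma 2.4, the representation $\rho=\operatorname{Ind}_{\pi''\mathcal P}^\pi\chi$ is ordinary for all $\chi\in\Gamma$ outside a thin set. It is $\sigma$-fixed and has dimension prime to $\ell$. By Proposition 6.1, $\rho$ and $\tau\rho$ share a composition factor on $\pi_{(r)}$.

Restricting further, there is $h\in H$ such that $h\tau\chi$ and $\chi$ agree on $\pi''\cap\pi_{(r)}$. Both have order prime to $r$, so they agree on $\pi''$.

Thus $\Gamma$ is the union of a thin set and the finitely many subgroups $\{\chi:h\tau\chi=\chi\text{ on }\pi''\}$. One of these subgroups has finite index, so it equals the divisible group $\Gamma$. Lift the corresponding $h$ to $\pi$ and put $\tau'=h\tau$. Then $\tau'$ fixes every element of $\Gamma$, viewed as a character of $\pi''$.

For $v\in V$, let $t_v\in\mathbb Z[V]\subset\mathbb Z[H]$ be the sum of the distinct $\mathcal Q$-conjugates of $v$. It commutes with $\mathcal Q$, so it preserves $\Gamma$. For $\chi\in\Gamma$ we get
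$$t_v\chi=\tau'(t_v\chi)=\tau'(t_v)\chi.$$
By density, $t_v-\tau'(t_v)$ kills the image of $J_Y$ in the Jacobian of the cover defined by $\pi''$. Let $\overline{\mathcal P}$ be the image of $\mathcal P$ in $H$. By (S2),
$$\big(t_v-\tau'(t_v)\big)\sum_{y\in\overline{\mathcal P}}y=0\quad\text{in }\mathbb Z[H].$$
Since $V\cap\overline{\mathcal P}=1$, this gives $\tau'(t_v)=t_v$. So $\tau'(v)$ is $\mathcal Q$-conjugate to $v$.

Hence $V$ is the union of the subspaces $\ker(\tau'-y)$, where $y$ runs over the image of $\mathcal Q$ in $GL(V)$. There are fewer than $s$ such subspaces, so one of them is $V$. Thus $\tau'$ agrees on $V$ with some $y\in\mathcal Q$. By (S1), $\pi/\pi'$ acts faithfully on $V$. So $\tau'$ and $y$ induce the same automorphism of $\pi/\pi'$.

This holds for every $\pi'$. By compactness, $\beta^{-1}\sigma^\kappa\beta$ lies in the image of $\overline{\langle\sigma\rangle}$ in $\operatorname{Out}(\pi)$. By (S3), it equals $\sigma^\kappa$. ∎

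The exponent $\kappa$ does not depend on $\ell$. So $\beta$ commutes with $\operatorname{Gal}(k/\mathbb F_{q^\kappa})$ in $\operatorname{Out}(\pi)$. By (F1), it is induced by an automorphism $\varphi$ of the scheme $X$.

For $s\ne p,s_0$, the automorphism $\varphi$ acts trivially on $T_s$, hence on $H^2(X,\mathbb Z_s)$. So it fixes all roots of unity of order prime to $ps_0$. These generate $k$, by Zsigmondy's theorem. Thus $\varphi$ is $k$-linear, and $\varphi=1$ by (S1). This proves Theorem B. ∎

## 7. Proof of Theorem A and the Corollary

**Proper curves of genus at least 3.** The last paragraph of §6 shows that an isomorphism of such curves, as schemes, is determined by its action on the modules $T_s$ for $s\ne p$. This gives injectivity.

For surjectivity, let $\alpha:\pi_1(X_1)\to\pi_1(X_2)$ be an isomorphism, and use it to identify both groups with $\pi$. Choose models of both curves over one field $\mathbb F_q$, and let $F_1,F_2\in G=\operatorname{Out}(\pi)$ be the two Frobenius elements. They act semisimply on each $T_s$, with characteristic polynomials independent of $s$. After enlarging $q$, no ratio of two distinct eigenvalues of $F_j$ is a root of unity. Then, on $T_s\otimes\mathbb Q$, each $F_j$ is a polynomial in $F_j^m$ for every $m\geq1$.

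Fix a prime $s\ne p$ and an $s$-Sylow subgroup $\mathcal S\subset G$. For $s'\ne p,s$, the image of $\mathcal S$ in $GL(T_{s'})=GL_{2g}(\mathbb Z_{s'})$ is finite. By Jordan's theorem it has an abelian normal subgroup whose index is bounded in terms of $g$ alone.

So there is $n\ge1$ such that, for all $x,y\in\mathcal S$, the commutator $[x^n,y^n]$ acts trivially on every $T_{s'}$ with $s'\ne p,s$. Theorem B, with $s_0=s$, gives
$$[x^n,y^n]=1\qquad(x,y\in\mathcal S).$$

The image of $\mathcal S$ in $GL(T_s)$ has finite index in the image of $G$. Hence some positive powers of $F_1$ and $F_2$ commute on $T_s$. By the choice of $q$, the elements $F_1$ and $F_2$ themselves commute on $T_s$. This holds for every $s\ne p$. By Theorem B again, $F_1$ and $F_2$ commute in $G$.

Now (F1) shows that $F_2$ is induced by an automorphism of the scheme $X_1$. The subgroup $\operatorname{Gal}(k/\mathbb F_q)$ has finite index in the group of such automorphisms. So $F_2^m\in\overline{\langle F_1\rangle}$ for some $m\geq 1$. The elements $F_1$ and $F_2$ have the same image under the character in (S3), so $F_2^m=F_1^m$.

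Thus $\alpha$ is Frobenius-equivariant over $\mathbb F_{q^m}$. By (F1), it is induced by an isomorphism of schemes $X_1\to X_2$.

**The general case.** Let $\alpha:\pi(U_1)\to\pi(U_2)$ be an isomorphism. For an open normal subgroup $\Delta\subset\pi(U_1)$, let $Y_{1,\Delta}$ and $Y_{2,\Delta}$ be the smooth compactifications of the covers defined by $\Delta$ and $\alpha(\Delta)$. By (F2), they have the same genus.

For $\Delta'\subset\Delta$, the Riemann–Hurwitz formula then shows that $Y_{1,\Delta'}\to Y_{1,\Delta}$ is étale if and only if $Y_{2,\Delta'}\to Y_{2,\Delta}$ is étale. So $\alpha$ induces isomorphisms
$$\alpha_\Delta:\pi_1(Y_{1,\Delta})\to\pi_1(Y_{2,\Delta}).$$

For small $\Delta$, the genus is at least $3$ and both covers are ramified over every puncture. By the proper case, $\alpha_\Delta$ is induced by a unique isomorphism $\varphi_\Delta:Y_{1,\Delta}\to Y_{2,\Delta}$. Uniqueness makes $\varphi_\Delta$ equivariant for the covering groups, identified by $\alpha$.

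For $\Delta'\subset\Delta$, the isomorphism $\varphi_{\Delta'}$ therefore descends to the level $\Delta$. The descended map acts on rational Tate modules in the same way as $\varphi_\Delta$, so it equals $\varphi_\Delta$.

The maps $\varphi_\Delta$ thus form an $\alpha$-equivariant isomorphism of towers. It descends to an isomorphism between the compactifications of $U_1$ and $U_2$. This isomorphism matches the branch loci, which are the sets of punctures. We obtain an isomorphism $U_1\to U_2$ inducing $\alpha$.

Any isomorphism inducing $\alpha$ lifts to an $\alpha$-equivariant isomorphism of towers. That lift must equal $(\varphi_\Delta)$, which proves uniqueness. ∎

**Proof of the Corollary.** Tame fundamental groups of curves are topologically finitely generated, so they are determined by their finite quotients [FJ, §16.10]. Hence $\pi_1^{\rm t}(U')\cong\pi_1^{\rm t}(U)$. By Theorem A, the outer automorphism group of this group has an open subgroup isomorphic to $\widehat{\mathbb Z}$.

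Choose a model of $U'$ over a finitely generated field. After a finite extension, the Galois image lies in that abelian subgroup, and so has infinite centralizer. By (F3), $U'$ is isotrivial. That is, $U'\cong U''\times_k\Omega$ for a curve $U''$ over $k$.

The tame fundamental group is unchanged by this base change. Theorem A gives $U''\cong U$ as schemes, which means that $U''$ is $k$-isomorphic to a Frobenius twist of $U$. ∎

## References

[BKT] F. Bogomolov, M. Korotiaev, Y. Tschinkel, *A Torelli theorem for curves over finite fields*, Pure Appl. Math. Q. 6 (2010), 245–294.

[Bo] J. Boxall, *Sous-variétés algébriques de variétés semi-abéliennes sur un corps fini*, in Number Theory (Paris, 1992–1993), London Math. Soc. Lecture Note Ser. 215, 1995.

[FJ] M. Fried, M. Jarden, *Field Arithmetic*, 3rd ed., Springer, 2008.

[Jo] K. Joshi, *Stability and locally exact differentials on a curve*, C. R. Math. Acad. Sci. Paris 338 (2004).

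[Mo] S. Mochizuki, *Absolute anabelian cuspidalizations of proper hyperbolic curves*, J. Math. Kyoto Univ. 47 (2007), 451–539.

[PS] F. Pop, M. Saïdi, *On the specialization homomorphism of fundamental groups of curves in positive characteristic*, in Galois Groups and Fundamental Groups, MSRI Publ. 41, 2003.

[R1] M. Raynaud, *Sections des fibrés vectoriels sur une courbe*, Bull. Soc. Math. France 110 (1982).

[R2] M. Raynaud, *Sur le groupe fondamental d'une courbe complète en caractéristique $p>0$*, Proc. Sympos. Pure Math. 70, 2002.

[Sa] A. Sarashina, *Reconstruction of one-punctured elliptic curves in positive characteristic by their geometric fundamental groups*, Manuscripta Math. 163 (2020).

[ST] M. Saïdi, A. Tamagawa, *A refined version of Grothendieck's anabelian conjecture for hyperbolic curves over finite fields*, arXiv:1708.08773.

[St] J. Stix, *Affine anabelian curves in positive characteristic*, Compositio Math. 134 (2002); *Projective anabelian curves in positive characteristic and descent theory for log-étale covers*, Bonner Math. Schriften 354, 2002.

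[T1] A. Tamagawa, *On the fundamental groups of curves over algebraically closed fields of characteristic $>0$*, Internat. Math. Res. Notices (1999), no. 16.

[T2] A. Tamagawa, *Fundamental groups and geometry of curves in positive characteristic*, Proc. Sympos. Pure Math. 70, 2002.

[T3] A. Tamagawa, *On the tame fundamental groups of curves over algebraically closed fields of characteristic $>0$*, in Galois Groups and Fundamental Groups, MSRI Publ. 41, 2003.

[T4] A. Tamagawa, *Finiteness of isomorphism classes of curves in positive characteristic with prescribed fundamental groups*, J. Algebraic Geom. 13 (2004).

[To] J. Tong, *Diviseur thêta et formes différentielles*, arXiv:0712.2046.

[Y1] Y. Yang, *Maximums of generalized Hasse–Witt invariants and their applications to anabelian geometry*, arXiv:2103.01073.

[Y2] Y. Yang, *Moduli spaces of fundamental groups of curves in positive characteristic I*, arXiv:2010.01806.
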